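\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Nov}{\mathrm{Nov}}

\title{A virtual fibring theorem in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{57M50, 57R70}

\begin{document}

\begin{abstract}
We show that every arithmetic hyperbolic 4-manifold, and every hyperbolic 4-manifold commensurable with a Coxeter polytope, has a finite cover with a circle-valued Morse function whose critical points all have index two. This follows from a four-dimensional version of Agol's fibring criterion.
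\end{abstract}

\maketitle

\section*{Introduction}

By the work of Agol and Wise \cite{A1,A2,W}, every hyperbolic 3-manifold has a finite cover that fibres over the circle. This paper is about the four-dimensional counterpart of that statement.

Our hyperbolic manifolds are complete with finite volume, and we make them compact by truncating the cusps. A hyperbolic 4-manifold $M$ never fibres over the circle, since
$$\chi(M)=\frac{3}{4\pi^2}\Vol(M)>0.$$
Battista and Martelli \cite{BM} introduced the following substitute. A smooth map $f\colon M\to S^1$ on a compact 4-manifold is a \emph{perfect circle-valued Morse function} if it restricts to a fibration on $\partial M$ and all its critical points are non-degenerate of index 2. There are then $\chi(M)$ critical points, which is the least possible number. They asked whether every hyperbolic manifold has a finite cover with a perfect circle-valued Morse function. We know of two kinds of results in this direction.

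\begin{enumerate}
\item There are examples in two commensurability classes of 4-manifolds, those of the ideal 24-cell and of the right-angled 120-cell \cite{BM}; see also \cite{M}. They come from combinatorial properties of particular polytopes, following \cite{JNW}. For examples in dimensions five and seven, see \cite{IMM,Guo}.
\item By Kielak's theorem \cite{K}, if $\pi_1(M)$ is virtually residually finite rationally solvable (RFRS), then a finite-index subgroup maps onto $\matZ$ with finitely generated kernel. This is a necessary condition for a perfect function to exist on a cover, but it gives no way to remove the critical points of index 1 and 3 in a smooth 4-manifold.
\end{enumerate}

We answer here the question for the classical families of hyperbolic 4-manifolds:

\begin{thm}\label{thm:main}
Let $M$ be a hyperbolic $4$-manifold that is either
\begin{enumerate}
\item[(a)] arithmetic, or
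\item[(b)] commensurable with a Coxeter polytope, or
\item[(c)] closed and glued from arithmetic pieces.
\end{enumerate}
Then a finite cover of $M$ has a perfect circle-valued Morse function.
\end{thm}

In (c), a \emph{piece} is a component of a closed arithmetic manifold cut along disjoint, two-sided, totally geodesic hypersurfaces, and the pieces are glued isometrically along their boundaries. This includes the closed non-arithmetic manifolds of \cite{GPS,BT}. Case (b) includes all five commensurability classes of small cusped manifolds considered by Riolo \cite{R}, only one of which appears in (1).

\begin{cor*}
Each manifold in Theorem \ref{thm:main} has finite covers of arbitrarily large degree that admit handle decompositions with a bounded number of handles of index different from $2$.
\end{cor*}

Theorem \ref{thm:main} follows from a topological criterion. Agol \cite{A1} proved that a closed aspherical 3-manifold with RFRS fundamental group virtually fibres. We prove a four-dimensional version for the manifolds having a \emph{hierarchy}, that is, those which can be cut into balls by successive cuts along aspherical $\pi_1$-injective hypersurfaces.

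\begin{thm}\label{thm:criterion}
Let $M$ be a compact, connected, oriented, smooth $4$-manifold whose boundary components, if any, are aspherical and $\pi_1$-injective. If $M$ has a hierarchy and $\pi_1(M)$ is virtually RFRS, then a finite cover of $M$ has a perfect circle-valued Morse function. In particular, $M$ virtually fibres over the circle if and only if $\chi(M)=0$.
\end{thm}

We prove Theorem \ref{thm:criterion} by removing the zeros of a closed 1-form from the hypersurfaces of the hierarchy, one at a time. At each step the form is already prescribed on the boundary of the next hypersurface. We extend it without zeros outside some taut sutured manifolds. The theorems of Herrmann \cite{Her} and Kielak then give a finite cover, and a small perturbation of the form, that deal with all the lifts of these sutured manifolds at once.

Throughout the process we keep a condition on the boundary of the part of $M$ that remains to be treated: the form points inward at the tangencies of index 0 and 1, and outward at those of index 2 and 3. In the end we are left with some 4-balls satisfying this condition. We cut them further, until each can be filled with at most one critical point, of index 2.

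The idea of passing from dimension three to four along a hierarchy comes from the work of Davis--Okun, Davis--Edmonds and Okun--Schreve on Euler characteristics and $\ell^2$-homology \cite{DO,DE,OS}. The use of the double of a sutured manifold follows Gabai and Agol \cite{G1,A1}. The sweep-out that we use to cut the balls is in the spirit of the Rubinstein--Scharlemann approach to Waldhausen's theorem \cite{Rie}.

\subsection*{Structure of the paper}

Hierarchies are introduced in Section \ref{sec:hier}, where Theorem \ref{thm:main} is reduced to Theorem \ref{thm:criterion}. The three-dimensional step is carried out in Section \ref{sec:hyp}, and the Morse function is built in Section \ref{sec:constr}.

\section{The hierarchies}\label{sec:hier}

We give the definitions in Section \ref{sec:def}, and treat the hyperbolic manifolds in Section \ref{sec:examples}.

From now on manifolds are smooth, compact and oriented, unless otherwise stated. The words ``aspherical'' and ``$\pi_1$-injective'' refer to each connected component. Aspherical 3-manifolds are irreducible, by the Poincar\'e conjecture.

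\subsection{The definitions}\label{sec:def}

Let $N$ be a properly embedded hypersurface in a 4-manifold $X$. We write $X|N$ for the complement of an open tubular neighbourhood of $N$, with rounded corners. A \emph{hierarchy} for $X$ is a sequence
$$X=X_0,\quad X_1=X_0|N_0,\quad\ldots,\quad X_k=X_{k-1}|N_{k-1},$$
where each $N_i$ is aspherical and $\pi_1$-injective in $X_i$, and each component of $X_k$ is diffeomorphic to the 4-ball. By van Kampen's theorem, all the $X_i$ and $N_i$ are $\pi_1$-injective in $X$. A hierarchy lifts to every finite cover. By splitting each step in two, we always assume that the components of $N_i$ are either all closed or all with boundary.

We refer to \cite{A1} for the definition of RFRS, which we use only through Lemma \ref{lem:kielak}. The property passes to subgroups. Subgroups of right-angled Coxeter groups are virtually RFRS \cite{A1}, and hence so are finitely generated virtually special groups \cite{HW1}.

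\subsection{The hyperbolic manifolds}\label{sec:examples}

Theorem \ref{thm:main} follows from Theorem \ref{thm:criterion} and the next proposition, which collects known facts.

\begin{prop}\label{prop:examples}
Every manifold $M$ in Theorem \ref{thm:main} has a finite cover satisfying the hypotheses of Theorem \ref{thm:criterion}.
\end{prop}

\begin{proof}
We may assume that $M$ is oriented. Its boundary components are flat and $\pi_1$-injective.

In dimension four all arithmetic lattices are defined by quadratic forms, so in case (a) the group $\pi_1(M)$ is virtually RFRS by Bergeron, Haglund and Wise \cite{BHW}. In case (b) this holds because Coxeter groups are virtually special \cite{HW2}. In case (c) the group is word hyperbolic, and splits as a finite graph of groups with quasiconvex edge groups and virtually compact special vertex groups. By Wise's hierarchy theorem \cite{W} it is virtually compact special, and its quasiconvex subgroups are separable \cite{HW1}.

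In cases (a) and (b), there are finitely many immersed, finite-volume, totally geodesic hypersurfaces of $M$ whose lifts cut $\matH^4$ into convex polytopes of finite volume. In case (b) we take the mirrors of the reflection group. In case (a), the hyperplanes that are rational over the field of definition are dense and have finite-volume quotients. By compactness, we can choose finitely many orbits of them so that every geodesic meeting the truncated manifold crosses one transversely. For each cusp, we add the orbits of three linearly independent rational hyperplanes through a corresponding ideal point. No complementary region is then preserved by a loxodromic or a parabolic element. So each region embeds in the complete manifold. It has finitely many sides, since the arrangement is locally finite and is a product in the cusps.

After passing to a finite cover and lifting, these hypersurfaces become embedded and two-sided, by the separability of their fundamental groups \cite{Be}. We cut along them in turn, each time using the part of the hypersurface that meets the interior of the current manifold. Before truncating the cusps, this part and the current manifold are locally convex. So the cutting hypersurface is aspherical and $\pi_1$-injective. We end with truncated convex polytopes. This is a piecewise-linear hierarchy with locally flat hypersurfaces. It gives a smooth one, by existence and uniqueness of smoothings in dimension at most four.

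In case (c), we apply this construction to the arithmetic manifold containing a given piece, cutting first along the hypersurfaces that define the piece. This shows that a finite cover of the piece has a hierarchy. By separability, $M$ has a finite regular cover in which every lift of every piece covers the manifold just obtained. There we cut first along the boundaries of the pieces, and then along their hierarchies.
\end{proof}

\section{The hypersurfaces}\label{sec:hyp}

In this section we remove the zeros of a closed 1-form from one hypersurface. Let us first fix some terminology.

Let $\alpha$ be a closed 1-form on a manifold $X$, with no zeros on $\partial X$. A \emph{tangency} is a zero of the restriction $\alpha|_{\partial X}$. It is \emph{inward} if $\alpha$ is positive on the vectors pointing into $X$, and \emph{outward} otherwise. A non-degenerate tangency has an \emph{index}, which is the Morse index of a local primitive of $\alpha|_{\partial X}$. We use the same words for a function and for its differential.

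A closed 1-form on a 3-manifold is \emph{regular} if it has no zeros, its tangencies are non-degenerate, those of index 0 are inward, and those of index 2 are outward. There is no condition on the saddles.

\begin{prop}\label{prop:regular}
Let $M$ be a connected $4$-manifold with RFRS fundamental group, and $\omega$ a closed $1$-form on $M$. Let $N\subset M$ be an aspherical, $\pi_1$-injective, three-dimensional submanifold, whose components are all closed or all have boundary. For every $\delta>0$ there are
\begin{itemize}
\item a finite cover $M'\to M$, in which we call $N'$ the full preimage of $N$,
\item a closed $1$-form $\omega'$ on $M'$ that is $\delta$-close to the pull-back of $\omega$ in the $C^1$ norm,
\item a function $u\colon N'\to\matR$ vanishing on $\partial N'$,
\end{itemize}
such that $\omega'|_{N'}+du$ is regular.
\end{prop}

We confine the zeros to some ``blocks'' in Section \ref{sec:blocks}, give an algebraic condition for a block to have a form without zeros in Section \ref{sec:oneblock}, and prove the proposition in Section \ref{sec:allblocks}.

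We will use twice the following model. Let $W$ be a cobordism with a Morse function $h\colon W\to[a,b]$, and let $L$ be a manifold bounded by $h^{-1}(a)$. Extend $h$ to $L\cup W$, with $h<a$ in the interior of $L$, and consider the \emph{epigraph}
\begin{equation}\label{eq:epi}
\big\{(x,t)\in(L\cup W)\times[a,b]\ \big|\ t\geq h(x)\big\}.
\end{equation}
This is a collar of $L\cup W$, pinched along the boundary. Its bottom is $L$, its side is the graph of $h$ over $W$, and its top is a copy of $L\cup W$. The function $t$ has no critical points and restricts to $h$ on the side, where all its tangencies are inward. The same model upside down has outward tangencies.

\subsection{The blocks}\label{sec:blocks}

A \emph{block} is a connected irreducible 3-manifold $Y$ with a decomposition $\partial Y=R_-\cup A\cup R_+$ such that:
\begin{itemize}
\item $A$ is a possibly empty union of disjoint annuli, the \emph{sutures}, each joining $\partial R_-$ to $\partial R_+$;
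\item $R_-$ and $R_+$ are disjoint, non-empty, $\pi_1$-injective surfaces, with no sphere or disc components;
\item both $R_-$ and $R_+$ minimise the Thurston norm in their class in $H_2(Y,A)$.
\end{itemize}
Thus a block is a taut sutured manifold. A connected finite cover of a block is a block, since the Thurston norm is multiplicative under finite covers \cite[Corollary 6.13]{G1}.

A saddle of a Morse function on $S^2$ with distinct critical values is \emph{merging} if it joins two circles of the level below it.

\begin{lemma}\label{lem:blocks}
Let $N$ be a connected aspherical $3$-manifold with $\partial N\neq\emptyset$. Let $f_0\colon N\to S^1$ be a map whose restriction to $\partial N$ is Morse with distinct critical values. Then $f_0$ is homotopic relative to $\partial N$ to a map $f$ such that:
\begin{enumerate}
\item the critical points of $f$ lie in the interior of finitely many disjoint $\pi_1$-injective blocks;
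\item each block is a component of some $f^{-1}[a,b]$, where $[a,b]$ contains no critical value of $f|_{\partial N}$, and has $R_-\subset f^{-1}(a)$, $R_+\subset f^{-1}(b)$ and $A\subset\partial N$;
\item the tangencies of index $0$ are inward, and those of index $2$ are outward.
\end{enumerate}
If $N$ is a ball, then there are no blocks and the inward saddles are precisely the merging ones.
\end{lemma}

\begin{proof}
Choose at least three regular values $t_1,\ldots,t_m$ of $f_0|_{\partial N}$, in cyclic order, with at most one critical value between two consecutive ones. Consider the maps $f$ that are homotopic to $f_0$ relative to $\partial N$, are transverse to the $t_i$, and whose levels $S_i=f^{-1}(t_i)$ have no sphere components. Recall that we can compress the surface $\bigcup S_i$ by a homotopy of $f$. We can also delete a sphere, together with the closed components inside the ball that it bounds \cite[Chapter 6]{Hem}.

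Each $\chi(S_i)$ is at most the number of circles in $\partial S_i$. So we can choose $f$ that maximises $\sum\chi(S_i)$ and, subject to this, minimises the total number of components. Each $S_i$ is then $\pi_1$-injective. Otherwise the loop theorem gives a compression, which either increases $\sum\chi(S_i)$ or turns a torus into a sphere that we can delete.

Fix $i$, and set $V=f^{-1}[t_i,t_{i+1}]$ and $W=V\cap\partial N$. Let $S\subset V$ be a surface that divides $V$ into a lower part containing $S_i$ and an upper part containing $S_{i+1}$. If $\partial S$ is parallel to $\partial S_j$ for some $j\in\{i,i+1\}$, then $S$ can replace $S_j$ as a level of $f$. Therefore
\begin{equation}\label{eq:max}
\chi(S\text{ with its spheres removed})\leq\chi(S_j).
\end{equation}

Let $S^+$ and $S^-$ be the surfaces $S_i\cup W$ and $S_{i+1}\cup W$, pushed into $V$. We claim that one of the following holds:
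\begin{itemize}
\item[$(+)$] $S^+$ has no spheres, $\chi(S^+)=\chi(S_{i+1})$, and $W$ contains no critical point of index 2;
\item[$(-)$] $S^-$ has no spheres, $\chi(S^-)=\chi(S_i)$, and $W$ contains no critical point of index 0.
\end{itemize}
Suppose first that $W$ has no critical point of index 0 or 2. Then neither surface has spheres, and \eqref{eq:max} gives $|\chi(S_{i+1})-\chi(S_i)|\leq-\chi(W)$. If $W$ has no critical points we are done. If it has a saddle, then $\chi(W)=-1$. In this case $\chi(S_{i+1})-\chi(S_i)$ is odd, because the number of boundary circles changes by one, and the claim follows. Suppose next that $W$ has a minimum, so that $\chi(W)=1$. Then $S^+$ has no spheres and $S^-$ has at most one. By \eqref{eq:max} we get $\chi(S_i)+1\leq\chi(S_{i+1})$ and $\chi(S_{i+1})-1\leq\chi(S_i)$, so $(+)$ holds. A maximum gives $(-)$ in the same way.

By symmetry, assume $(+)$. The region between $S_i$ and $S^+$ is an epigraph \eqref{eq:epi}. So we can modify $f$ in $V$ in such a way that $S^+$ is a level, there are no critical points in this region, and the tangency in $W$, if any, is inward. The surface $S^+$ is $\pi_1$-injective. Indeed, its closed components are parallel to components of $S_i$; and after replacing $S_{i+1}$ with $S^+$, a compression of any other component would contradict the maximality of $\sum\chi(S_j)$.

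Let $Y$ be a component of the region between $S^+$ and $S_{i+1}$, with $R_-=Y\cap S^+$, $R_+=Y\cap S_{i+1}$ and $A=Y\cap\partial N$. It is irreducible and $\pi_1$-injective. If $R_-$ or $R_+$ were empty, then $\partial Y$ would consist, up to isotopy, of closed components of a single level $S_j$. We could delete them by a homotopy, against our choice of $f$.

If $R_\pm$ has a disc component, then so does $R_\mp$ across the adjacent suture. In this case $Y\cong D^2\times[0,1]$, and we choose $f$ with no critical points in $Y$.

Otherwise the sutures are $\pi_1$-injective, and we show that $Y$ is a block. By \eqref{eq:max} we have $\chi(R_-)\leq\chi(R_+)$ for every component of the region, and equality follows from $(+)$. Let $S\subset Y$ represent $[R_+]\in H_2(Y,A)$. There is a locally constant function $Y\setminus S\to\matZ$ that jumps by one across $S$, and equals $0$ on $R_-$ and $1$ on $R_+$. Keep only the components of $S$ that lie between the values $0$ and $1$. Cap their trivial boundary curves with discs, and join adjacent boundary curves with annuli until one is left in each suture. This does not increase the Thurston norm, and the resulting surface has no discs. By \eqref{eq:max}, its norm is at least $-\chi(R_+)$. So $Y$ is a block.

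Doing this for every $i$, with thin product regions left around the levels $S_i$, we get (1)--(3). If $N$ is a ball, all the surfaces $S_i$ consist of discs, so there are no blocks. A saddle is inward precisely when $\chi(S_{i+1})=\chi(S_i)-1$, which now means that it is merging.
\end{proof}

\subsection{One block}\label{sec:oneblock}

Given a group $G$ and a homomorphism $\psi\colon G\to\matR$, the \emph{Novikov ring} $\Nov(G,\psi)$ consists of the formal sums $\sum a_gg$ with $a_g\in\matQ$ that have finitely many non-zero terms in each set $\{\psi\leq c\}$. Let $(Y,R)$ be a finite CW pair with $Y$ connected, and $\psi\in H^1(Y;\matR)$. We say that the pair is \emph{$\psi$-acyclic} if
$$H_*\big(Y,R;\Nov(\pi_1(Y),\psi)\big)=H_*\big(Y,R;\Nov(\pi_1(Y),-\psi)\big)=0.$$
When $R=\emptyset$, the vanishing of $H_0$ forces $\psi\neq0$.

We need three classical facts on a connected aspherical 3-manifold $Z$ with empty or $\pi_1$-injective toral boundary.
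\begin{itemize}
\item[(F1)] If $\psi$ is rational and $Z$ is $\psi$-acyclic, then a positive multiple of $\psi$ is represented by a fibration $Z\to S^1$. Indeed, $\ker\psi$ is finitely generated by Sikorav's theorem (see \cite[Section 3]{K} for rational coefficients), so Stallings' theorem \cite{S} applies.
\item[(F2)] The classes of the fibrations are the integral points of finitely many open cones. Either the Thurston norm vanishes identically, or on the closure of each cone it equals $-\langle e,\cdot\,\rangle$, where $e$ is the relative Euler class of the tangent bundle of the fibres \cite{T}.
\item[(F3)] Let $Z$ be fibred, and $R\subset Z$ a properly embedded, oriented, incompressible and boundary-incompressible surface, possibly disconnected. Suppose that $\partial R$ is transverse to the fibres, and that no component of $R$ is isotopic into a fibre. Then $R$ can be isotoped, keeping $\partial R$ transverse, so that it is transverse to the fibres except at finitely many saddles. This is the Roussarie--Thurston general position \cite{Ro,T}; see also \cite{GY}.
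\end{itemize}

\begin{lemma}\label{lem:oneblock}
Let $Y$ be a block and $\psi\in H^1(Y;\matZ)$. Suppose that $(Y,R_+)$ and $(Y,R_-)$ are $\psi$-acyclic, and that $\psi$ is non-zero on each component of $A$, $R_+$ and $R_-$. Then $\psi$ is represented by a closed $1$-form $\alpha$ without zeros such that:
\begin{enumerate}
\item the tangencies on $R_-$ are inward, and those on $R_+$ are outward;
\item the restrictions of $\alpha$ to $A$ and to $\partial A$ have no zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=Y\cup\bar Y$ be the double of $Y$ along $R=R_+\cup R_-$. It is aspherical, and its boundary consists of $\pi_1$-injective tori. Co-orient $R_+$ out of $Y$ and $R_-$ into $Y$, and let $\theta\in H^1(Z;\matZ)$ be dual to $R$. The surface $R$ minimises the Thurston norm in $Z$ \cite[Section 3]{G1}. Extend $\psi$ to $Z$ through the folding map $Z\to Y$, and set $\psi_k=\psi+k\theta$.

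We claim that $Z$ is $\psi_k$-acyclic for all large $k$. Take a cell structure on $Z$ in which $Y$, $\bar Y$ and $R_\pm$ are subcomplexes. The universal cover of $Z$ is a tree of copies of the universal covers of $Y$ and $\bar Y$. Give each copy an integer level, which increases by one when we cross $R$ positively. Assign each open cell to the highest copy containing it. Then the cellular differential splits as $\partial=\partial_0+\partial_1$, where $\partial_0$ is induced from $C_*(Y,R_+)\oplus C_*(\bar Y,R_-)$ and $\partial_1$ raises the level by one.

Fix a $\psi$-equivariant height function on the cells. Define the weight of a cell as its height plus $k$ times its level. The chains over $\Nov(\pi_1(Z),\psi_k)$ are the infinite chains with finitely many cells below each weight. By hypothesis, $\partial_0$ has a chain contraction $\kappa$ given by finite matrices over the Novikov rings of $Y$ and $\bar Y$. So there is a constant $c$, independent of $k$, such that $\kappa$ lowers the weight by at most $c$ and $\partial_1$ raises it by at least $k-c$. Hence
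$$\partial\kappa+\kappa\partial=1+E,$$
where $E$ raises the weight by at least $k-2c$. If $k>2c$, the null-homotopic chain map $1+E$ is invertible by a geometric series, and so the homology vanishes. For $-\psi_k$ we reverse the co-orientation and exchange the roles of $R_+$ and $R_-$. This proves the claim.

By (F1) and (F2), infinitely many $\psi_k$ lie in the same fibred cone, whose closure thus contains $\theta$. Let $p\colon Z\to S^1$ be a fibration in one of these classes. On $Y$, and in particular on $R$, the class $\psi_k$ restricts to $\psi$. So we can make $\partial R$ transverse to the fibres, and no component of $R$ is isotopic into a fibre. No component of $R$ is a boundary-parallel annulus, since each boundary torus contains one curve of $\partial R_+$ and one of $\partial R_-$. Thus $R$ is boundary-incompressible. By (F3), after an isotopy of $p$, the surface $R$ is tangent to the fibres only at saddles.

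Let $s_+$ and $s_-$ be the numbers of saddles where $dp$ agrees and disagrees with the co-orientation of $R$. The Poincar\'e--Hopf formula gives
$$-\chi(R)=s_++s_-,\qquad-\langle e,[R]\rangle=s_+-s_-.$$
Since $R$ is norm minimising, (F2) implies that $s_-=0$. The form $\alpha=dp|_Y$ is as required.
\end{proof}

\subsection{All the blocks}\label{sec:allblocks}

We need one cohomology class that works for every lift of every block.

\begin{lemma}\label{lem:kielak}
Let $M$ be a connected manifold with RFRS fundamental group. Let $(Y_j,R_j)$ be finitely many finite CW pairs with vanishing $\ell^2$-Betti numbers, where each $Y_j$ is connected and has a $\pi_1$-injective map to $M$. There are a finite cover $M'\to M$ and an open set $U\subset H^1(M';\matR)$, whose closure contains $H^1(M;\matR)$, such that every component of the pull-back of every $(Y_j,R_j)$ to $M'$ is $\psi$-acyclic for all $\psi\in U$.
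\end{lemma}

\begin{proof}
Set $G=\pi_1(M)$. Kielak's theorem \cite[Theorem 5.2]{K} says the following. Let $C_*$ be a bounded complex of finitely generated free $\matQ G$-modules that is acyclic over the Linnell skew field of $G$, or equivalently whose $\ell^2$-Betti numbers vanish. Then there are a finite-index subgroup $H<G$ and an open set $U=-U\subset H^1(H;\matR)$, whose closure contains $H^1(G;\matR)$, such that $\Nov(H,\psi)\otimes_{\matQ H}C_*$ is acyclic for all $\psi\in U$.

We apply this to the direct sum of the cellular chain complexes of the pull-backs of the pairs $(Y_j,R_j)$ to the universal cover of $M$. Its $\ell^2$-Betti numbers vanish, since these numbers are preserved by induction from a subgroup. Let $M'$ be the cover corresponding to $H$. Over $\matQ H$, the complex splits into one summand for each component $(Y',R')$ of the pull-backs to $M'$. Hence $H_*(Y',R';\Nov(H,\pm\psi))=0$. We conclude because $\Nov(\pi_1(Y'),\pm\psi)$ is a direct summand of $\Nov(H,\pm\psi)$ as a $\matQ\pi_1(Y')$-bimodule.
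\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
If $N$ is closed, the $\ell^2$-Betti numbers of its components vanish, by \cite{LL} and geometrisation. By Lemma \ref{lem:kielak} and (F1), in a finite cover there are rational classes arbitrarily close to $[\omega]$ that fibre every component of $N'$. This proves the closed case.

Suppose that all the components of $N$ have boundary. After a small perturbation and a rescaling, $\omega$ is the differential of a map $M\to S^1$ whose restriction to $\partial N$ is Morse with distinct critical values. Lemma \ref{lem:blocks} gives a map $f\colon N\to S^1$ and some blocks. The form $df-\omega|_N$ is the differential of a function vanishing on $\partial N$.

Herrmann proved that if $Y$ is a connected taut sutured manifold with infinite fundamental group, and with $R_\pm$ and the sutures $\pi_1$-injective, then the $\ell^2$-Betti numbers of $(Y,R_\pm)$ vanish \cite[Theorem 1.1]{Her}. Those of a circle vanish too. So we can apply Lemma \ref{lem:kielak} to the pairs $(Y,R_\pm)$ of all the blocks, together with one essential loop in each component of $A$, $R_+$ and $R_-$. We get a cover $M'$ and, clearing denominators, an integral class $\psi$ that satisfies the hypotheses of Lemma \ref{lem:oneblock} on every lifted block. We lift everything to $M'$ and keep the same notation. Let $\eta$ be a closed form representing $\psi$, and set $\omega'=\omega+\varepsilon\eta$ with $\varepsilon>0$ small.

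The form $df+\varepsilon\eta$ on $N'$ has no zeros outside the interior of the blocks, and its tangencies are as required. It remains to remove its zeros from each block $Y\subset f^{-1}[a,b]$, by adding the differential of a function supported in the interior of $Y$.

Let $\alpha=\eta+dv$ be the form on $Y$ given by Lemma \ref{lem:oneblock}. By (2), it defines on each suture a bundle over the circle with interval fibres. So after an isotopy of $(Y,R_\pm)$ we may assume that $\alpha$ is nowhere zero on the level circles of $f|_A$. Choose a collar $S^1\times[a,b]\times[0,1]$ of each suture, in which $f$ is the second coordinate and $\alpha$ is nowhere zero in the direction of $S^1$. By (1), the form $\alpha$ is nowhere a negative multiple of $df$ in a neighbourhood $\nu$ of $R_+\cup R_-$.

Let $\lambda\colon[a,b]\to[a,b]$ be non-decreasing, equal to the identity near the endpoints, and constant on an interval containing $f(Y\setminus\nu)$. Let $\mu\colon Y\to[0,1]$ be supported in the collars, depend only on the third coordinate, and equal $1$ near $A$. Set
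$$g=\mu f+(1-\mu)\,\lambda\circ f.$$
Then $g=f$ near $\partial Y$. The form $dg$ vanishes in the direction of $S^1$ in the collars. Outside them it is a non-negative multiple of $df$, supported in $\nu$. Hence $dg+\varepsilon\alpha$ has no zeros, for every $\varepsilon>0$.

Finally, take a compact neighbourhood of $\partial Y$ in which $dg\neq0$. Let $\rho$ be a function that vanishes near $\partial Y$ and equals $1$ outside this neighbourhood. For small $\varepsilon$, the form $dg+\varepsilon(\eta+d(\rho v))$ has no zeros. It differs from $df+\varepsilon\eta$ by the differential of $g-f+\varepsilon\rho v$, which is supported in the interior of $Y$.
\end{proof}

\section{The construction}\label{sec:constr}

In this section we prove Theorem \ref{thm:criterion}. We set up the induction in Section \ref{sec:adapted} and run it along the hierarchy in Section \ref{sec:cutM}. The resulting balls are simplified in Section \ref{sec:cutB} and filled in Section \ref{sec:fill}. Section \ref{sec:more} contains some consequences.

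\subsection{Adapted forms}\label{sec:adapted}

Let $X$ be a compact four-dimensional submanifold of the interior of $M$. A closed 1-form $\omega$ on $M$ is \emph{adapted} to $X$ if:
\begin{itemize}
\item all the zeros of $\omega$ lie in the interior of $X$, and $\omega|_{\partial M}$ has no zeros;
\item the tangencies of $\omega$ on $\partial X$ are non-degenerate;
\item those of index 0 and 1 are inward for $X$, and those of index 2 and 3 are outward.
\end{itemize}
This condition is $C^1$-open and lifts to finite covers. The first lemma allows us to change an adapted form inside $X$.

\begin{lemma}\label{lem:glue}
Let $\omega$ be adapted to $X$, and let $u\colon X\to\matR$ vanish on $\partial X$. Suppose that at each tangency $\omega+du$ is a positive multiple of $\omega$. Then $u$ extends to $M$ so that $\omega+du$ is adapted to $X$.
\end{lemma}

\begin{proof}
The forms $\omega+\lambda\,du$ have no zeros on $\partial X$ for $\lambda\in[0,1]$, and hence for $\lambda\in[-\kappa,1]$ with some $\kappa>0$. Extend $u$ smoothly to an outer collar of $X$ with coordinate $x\geq0$, and write there $u=xw$. Choose a compactly supported function $\rho$ on $[0,\infty)$, equal to $1$ near $0$, such that $\lambda(s)=(s\rho(s))'$ lies in $[-\kappa,1]$. Then
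$$d\big(\rho(x/\delta)\,u\big)=\lambda(x/\delta)\,w\,dx+O(\delta),$$
so the extension $\rho(x/\delta)u$ works for small $\delta$.
\end{proof}

The second lemma is the reason for our conditions on the indices.

\begin{lemma}\label{lem:cut}
Let $\omega$ be adapted to $X$, and let $N\subset X$ be a properly embedded hypersurface that avoids the tangencies on $\partial X$. Suppose that $\omega|_N+du$ is regular, for some function $u$ vanishing on $\partial N$. Then some form cohomologous to $\omega$ is adapted to $X|N$.

Its tangencies are those of $\omega$ on $\partial X$, together with one new tangency for each tangency $p\in\partial N$ of $\omega|_N+du$. If $p$ is inward of index $j$, the new one has index $j$ and lies on the side of $N$ towards which $\omega|_{\partial X}$ is positive at $p$. If $p$ is outward of index $j$, the new one has index $j+1$.
\end{lemma}

\begin{proof}
Extend $u$ to a function on $X$ that is supported near $N$ and vanishes on $\partial X$. By Lemma \ref{lem:glue}, we may then assume that $\omega|_N$ is itself regular.

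Let $y$ be a normal coordinate to $N$. Near $\partial N$ we use a product neighbourhood $\partial N\times\matR^2$, with coordinates $(x,y)$ on the second factor, in which $X=\{x\geq0\}$ and $N=\{x\geq0,\,y=0\}$. Let $D\subset\matR^2$ be obtained from $\{x\geq0,\,|y|\geq1\}$ by rounding each of the two corners with an arc whose interior has positive curvature. For small $\delta$, we realise $X|N$ as $\partial N\times\delta D$ near $\partial N$, and as $\{|y|\geq\delta\}$ along the rest of $N$.

Since $\omega|_N$ has no zeros, a new tangency can only appear near a zero $p$ of $\omega|_{\partial N}$. Let $j$ be the index of $p$. By the Morse lemma with parameters, near $p$ the form $\omega$ has a primitive $Q+G(x,y)$, where $Q$ is a quadratic form of index $j$ in two coordinates along $\partial N$. Write $dG(0)=a\,dx+b\,dy$. We have $a\neq0$ because $\omega|_N$ has no zeros, and $b\neq0$ because $p$ is not a tangency on $\partial X$. We may assume that $b>0$.

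Near $0$, the function $G$ has no critical points on the straight parts of $\partial(\delta D)$. On the two arcs, $G$ converges in $C^2$ to $ax+by$ after rescaling, as $\delta\to0$. If $a>0$, we get exactly one critical point: an inward non-degenerate minimum on the arc with $y>0$. In this case $p$ is inward for $N$, so the new tangency has index $j\leq1$. If $a<0$, we get exactly one critical point: an outward non-degenerate maximum on the arc with $y<0$. In this case $p$ is outward for $N$, so the new tangency has index $j+1\geq2$.
\end{proof}

\subsection{Cutting the manifold}\label{sec:cutM}

We now use the hierarchy.

\begin{prop}\label{prop:balls}
Let $M$ be as in Theorem \ref{thm:criterion}. Some finite cover of $M$ has a closed $1$-form adapted to a disjoint union of $4$-balls.
\end{prop}

\begin{proof}
We may assume that $\pi_1(M)$ is RFRS. We will replace $M$ by a finite cover several times, each time lifting the form and the hierarchy.

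If $M$ is closed, every closed form is adapted to $X_0=M$. Otherwise we apply Proposition \ref{prop:regular} to $N=\partial M$. In a finite cover we get a class whose restriction to $\partial M$ is represented by a closed form without zeros. We represent the class by a form that is pulled back from the latter on a collar of $\partial M$. This is adapted to the complement $X_0\cong M$ of a smaller collar.

Suppose that $\omega$ is adapted to the $i$-th stage $X_i$ of the hierarchy. After a small isotopy, $N_i$ avoids the tangencies on $\partial X_i$. We apply Proposition \ref{prop:regular} to $N_i$, with $\delta$ so small that both properties persist for $\omega'$. Lemma \ref{lem:cut} then gives a form on $M'$ adapted to the preimage of $X_{i+1}$. We conclude by induction.
\end{proof}

No more covers will be needed.

\subsection{Cutting the balls}\label{sec:cutB}

Let $h\colon S^3\to\matR$ be a Morse function with $c_j$ critical points of index $j$. We call
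$$g(h)=1-c_0+c_1=1-c_3+c_2$$
the \emph{genus} of $h$. It is non-negative, because $S^3$ is connected. If $\omega$ is adapted to a union of balls, the genus of one of the balls is that of a primitive of $\omega$ on its boundary.

\begin{prop}\label{prop:genus}
If $M$ has a closed $1$-form adapted to a disjoint union of balls, then it has one adapted to a disjoint union of balls of genus $0$ or $1$.
\end{prop}

\begin{proof}
Let $X$ be one of the balls, with boundary function $h$ of genus $g\geq2$. By induction, it suffices to cut $X$ into two balls of smaller genus.

Let $B\subset\partial X$ be a smooth 3-ball, with complementary ball $B^c$. Call $B$ \emph{generic} if the sphere $P=\partial B$ avoids the critical points of $h$, and $h|_P$ is Morse with distinct critical values. By pushing $B$ into $X$ we get a 3-ball $N$ that cuts $X$ into two 4-balls. If $B$ is generic, Lemmas \ref{lem:blocks} and \ref{lem:cut} give an adapted form in which these two balls replace $X$. The same lemmas show that the one adjacent to $B$ has genus
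\begin{equation}\label{eq:genus}
g(B)=1-\sum_q(-1)^{\ind(q)}-\sum_p(-1)^{\ind(p)}.
\end{equation}
Here $q$ runs over the critical points of $h$ in $B$ of index 0 and 1. The point $p$ runs over the minima and the merging saddles of $h|_P$ at which $h$ increases into $B$. A Morse function on $S^2$ has one more minimum than it has merging saddles, so
$$g(B)+g(B^c)=g.$$
We are thus looking for a generic $B$ with $0<g(B)<g$.

If $B$ is a small round ball about a regular point of $h$, then $g(B)=0$, and so $g(B^c)=g$. Join a small ball to the complement of a small ball by a path of balls in general position. These balls are generic, except at finitely many times when exactly one of the following occurs.
\begin{enumerate}
\item Two critical points of $h|_P$ are born or die, at a regular point of $h$. They are either a minimum and a merging saddle, or a maximum and a non-merging saddle. The function $h$ increases into the same side of $P$ at both points, so \eqref{eq:genus} does not change.
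\item Two critical values of $h|_P$ cross. Only the two points involved can change type, and the number of merging saddles stays the same. So at most one merging saddle is exchanged for another, and \eqref{eq:genus} changes by at most one.
\item The sphere $P$ crosses a critical point of $h$. This point changes side, and one critical point of $h|_P$ changes the side into which $h$ increases. Each of the two points changes \eqref{eq:genus} by at most one. If both affect \eqref{eq:genus}, then their contributions cancel. Indeed, by Morse's index formula, the sum of $(-1)^{\ind}$ over all the critical points of $h$ in $B$ and all the inward tangencies of $h$ on $\partial B$ is constantly equal to $\chi(B)$.
\end{enumerate}
So $g(B)$ goes from $0$ to $g$ in steps of size at most one, and some generic $B$ has $g(B)=1$.
\end{proof}

\subsection{Filling the balls}\label{sec:fill}

It remains to treat a ball of genus at most one.

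\begin{lemma}\label{lem:fill}
Let $h\colon S^3\to\matR$ be a Morse function with distinct critical values and genus $g\leq1$. Then $h$ extends to a Morse function on $B^4$ with exactly $g$ critical points, which are interior and of index $2$. The tangencies of index $0$ and $1$ of the extension are inward, and those of index $2$ and $3$ are outward.
\end{lemma}

\begin{proof}
Since $S^3$ is simply connected, the graph whose points are the components of the levels of $h$ is a tree. A critical point of index 1 either joins two components of the level below it, or adds a handle to one component. As the graph is a tree, the first case occurs precisely when two components of the sublevel set are joined, that is $c_0-1$ times. So exactly $g$ points of index 1 increase the genus of the levels, and exactly $g$ points of index 2 decrease it.

If $g=0$, all the regular levels consist of spheres. If $g=1$, there is in addition one torus. It is born from a sphere, some spheres then merge with it or split from it, and it finally turns back into a sphere.

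Cut $S^3$ along components of regular levels into connected cobordisms $W$, each with one critical point. We fill each of these surfaces with a ball or a solid torus. We want that, relative to the boundary,
\begin{itemize}
\item if the index is 0 or 1, the top filling of $W$ is the union of $W$ and the bottom filling;
\item if the index is 2 or 3, the bottom filling of $W$ is the union of $W$ and the top filling.
\end{itemize}
This is automatic when $\partial W$ consists of spheres. At the birth and at the death of the torus, the condition determines a solid torus. In the other cobordisms involving the torus, the union of $W$ with the ball that fills its sphere is a product. So the solid torus at one end determines the one at the other end.

If $g=1$, choose one of the cutting tori $T$. We propagate the solid tori upward from the birth and downward from the death, and get two solid tori $L$ and $L'$ bounded by $T$. Every sphere in $S^3$ bounds a ball on both sides, so $L$ and $L'$ are diffeomorphic, relative to $T$, to the two sides of $T$ in $S^3$. Their meridians thus intersect once, and $L'$ is obtained from $L$ by an integral surgery on its core.

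We now assemble a 4-manifold $V$. For each $W$ of index 0 or 1 we take the epigraph \eqref{eq:epi} over its bottom filling. For each $W$ of index 2 or 3 we take the upside-down model. Over a thin product neighbourhood of $T$ we insert the trace of the surgery from $L$ to $L'$, with its Morse function having one critical point of index 2. We glue these pieces along the fillings. The result is a connected oriented 4-manifold $V$ with $\partial V=S^3$, and an extension of $h$ to $V$ with the required critical points and tangencies.

In Morse theory with boundary, an inward tangency of index $j$ attaches a $j$-handle to the sublevel set, while an outward tangency does not change it; see \cite{La}. So $V$ has $c_0$ handles of index 0, $c_1$ handles of index 1, and $g$ handles of index 2. If $g=0$, then $V\cong B^4$. If $g=1$, then $V$ is obtained from $S^1\times B^3$ by attaching one 2-handle. The belt circle of this handle is a knot in $\partial V=S^3$ with a surgery giving $S^1\times S^2$. By Gabai's Property R theorem \cite{G3}, it is the 0-framed unknot. So the two handles cancel, and again $V\cong B^4$. Finally, every diffeomorphism of $S^3$ extends to $B^4$ by Cerf's theorem \cite{C}, so we can identify $V$ with $B^4$ relative to the boundary.
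\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By Propositions \ref{prop:balls} and \ref{prop:genus}, a finite cover $M'$ has a closed 1-form adapted to a union of balls of genus at most one. After a small perturbation, the function on the boundary of each ball has distinct critical values. By Lemma \ref{lem:glue}, we can replace the form in each ball with the differential of the function given by Lemma \ref{lem:fill}.

We get a closed 1-form on $M'$ whose zeros are non-degenerate of index 2, and whose restriction to $\partial M'$ has no zeros. These conditions are $C^1$-open, so we may assume that its class is rational. A positive multiple of the form is then the differential of a perfect circle-valued Morse function. This has $\chi(M')$ critical points, so it is a fibration when $\chi(M)=0$. Conversely, a manifold that virtually fibres has $\chi=0$.
\end{proof}

Together with Proposition \ref{prop:examples}, this proves Theorem \ref{thm:main}.

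\subsection{More consequences}\label{sec:more}

We first deduce the Corollary, as Battista and Martelli do for their examples.

\begin{proof}[Proof of the Corollary]
Let $f\colon M'\to S^1$ be perfect, with $M'$ connected. By lifting $f$ to a cover of the circle, we may assume that it is surjective on $\pi_1$. Fix a regular fibre $F$ and a handle decomposition of $F$. The $d$-fold cyclic cover of $M'$ determined by $f$ is obtained from $F\times[0,1]$ by attaching $d\cdot\chi(M')$ handles of index 2, and then a second copy of $F\times[0,1]$ along $F\times\{0,1\}$. The two products contribute a number of handles that does not depend on $d$.
\end{proof}

\begin{rem}
The proof of Theorem \ref{thm:criterion} can start from any closed 1-form $\omega$ on $M$, and changes its class only by adding arbitrarily small closed forms. So for every $\delta>0$ there are a finite cover and a closed form, $\delta$-close to the pull-back of $\omega$, whose class is a positive multiple of that of a perfect circle-valued Morse function.
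\end{rem}

\begin{rem}
Theorem \ref{thm:criterion} also applies to every closed orientable 4-manifold with a non-positively curved, virtually special, piecewise-linear cubulation. In a finite cover the hyperplanes are embedded and two-sided, and cutting along them gives a hierarchy, as in Proposition \ref{prop:examples}. This includes all non-positively curved cubulated 4-manifolds with word-hyperbolic fundamental group \cite{A2}. It also includes the manifolds defined by the right-angled Coxeter groups of flag triangulations of $S^3$. Those with $\chi=0$ virtually fibre over the circle.
\end{rem}

We do not answer the question of Battista and Martelli for an arbitrary hyperbolic 4-manifold. By Theorem \ref{thm:criterion}, it would be enough to find a finite cover with a hierarchy and with RFRS fundamental group.

\end{document}
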